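\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\cE}{\mathcal E}
\title[K\"ahler--Einstein potentials on the ball]{On the rigidity for K\"ahler--Einstein potentials on the ball and the sharp complex Moser--Trudinger inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every finite energy solution of the Monge--Amp\`ere mean field equation on the unit ball of $\mathbb C^n$ is a Fubini--Study potential, as conjectured by Berman and Berndtsson. No symmetry or smallness is assumed. We deduce the Moser--Trudinger inequality for plurisubharmonic functions at the critical exponent, on every bounded hyperconvex domain. The proof rests on a K\"ahler version of the Bochner formula that Qing used for conformally compact Einstein manifolds.
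\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the equation
\begin{equation}\label{MF}
(dd^cu)^n=a\,\frac{e^{-u}\,\nu}{\int_Be^{-u}\,d\nu}\quad\text{in }B,\qquad u=0\quad\text{on }S=\partial B,
\end{equation}
for a plurisubharmonic (psh) function $u$ on the unit ball $B\subset\mathbb C^n$. Here $a>0$, $dd^c=\frac{i}{2\pi}\partial\bar\partial$, and $\nu$ is Lebesgue measure normalized by $\nu(B)=1$. A smooth solution is the potential of a K\"ahler--Einstein metric of positive curvature that fills the standard CR sphere. The equation is also the Euler--Lagrange equation of the Moser--Trudinger functional for the complex Monge--Amp\`ere operator. For $n=1$ it is Liouville's equation, whose solutions are radial by the method of moving planes [GNN]. For $n\ge2$ that method is not available, since real reflections do not preserve the operator.

Berman and Berndtsson [BB1] solved \eqref{MF} variationally for $a<(n+1)^n$; see also Guedj, Kolev and Yeganefar [GKY]. They conjectured that all solutions are radial, and noted that this would give the sharp Moser--Trudinger inequality. Chi Li [Li] excluded smooth solutions for $a\ge(n+1)^n$ by a Pohozaev identity. The uniqueness results known to us require either circle symmetry [BB1], [GKY] or small $a$ [LP].

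The inequalities are in a similar state. They are known in sharp form for circle invariant functions on the ball [BB1], [BB2]. For general functions they are known with an arbitrarily small loss in the exponent [BB1], or with an extra polynomial factor [ACKPZ]; see also [De] and [WWZ].

To state our results, let $\Omega$ be a bounded hyperconvex domain. We write $\cE^1(\Omega)$ for Cegrell's class of psh functions with zero boundary values and finite energy
$$e(u)=\int_\Omega(-u)(dd^cu)^n,$$
and $\mathcal F(\Omega)$ for his class of finite total mass. The definitions are recalled in Section 2. Every bounded solution of \eqref{MF} lies in $\cE^1(B)$. Put $H_n=1+\frac12+\dots+\frac1n$.

\begin{theorem}\label{A}
Suppose that $u\in\cE^1(B)$ solves \eqref{MF}. Then $a<(n+1)^n$ and
$$u=(n+1)\log\big(1-t+t|z|^2\big),\qquad t=\frac{a^{1/n}}{n+1}.$$
\end{theorem}

\begin{theorem}\label{B}
Every $u\in\cE^1(B)$ satisfies
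\begin{equation}\label{Onofri}
\log\int_Be^{-u}\,d\nu<\frac{e(u)}{(n+1)^{n+1}}+H_n,
\end{equation}
and neither constant can be lowered.
\end{theorem}

\begin{theorem}\label{C}
Suppose that $\Omega\subset B$ is a hyperconvex domain.
\begin{enumerate}
\item[(i)] For every compact $K\subset\Omega$,
$$\nu(K)\le e^{H_n}\exp\big(-n\capa(K,\Omega)^{-1/n}\big).$$
\item[(ii)] If $u\in\cE^1(\Omega)$ and $e(u)\le1$, then
$$\int_\Omega\exp\big(n(-u)^{\frac{n+1}n}\big)\,d\nu\le1+2^{n+5}n\,e^{H_n}.$$
No uniform bound holds if the factor $n$ in the exponent is increased.
\item[(iii)] If $u\in\mathcal F(\Omega)$ has total Monge--Amp\`ere mass $m^n$, with $0\le m<n$, then
$$\int_\Omega e^{-u}\,d\nu\le\frac{n\,e^{H_n}}{n-m}.$$
\end{enumerate}
\end{theorem}

Energy, mass and capacity are invariant under dilations, so Theorem \ref{C} covers all bounded hyperconvex domains. For $n=1$, part (ii) is Moser's theorem [M], and \eqref{Onofri} goes back to Carleson and Chang [CC]. Part (i) removes the polynomial factor from the volume estimate of [ACKPZ]. Part (iii) lowers the pole $(n-m)^{-n}$ obtained there to a simple pole, which the example $u=m\log|z|^2$ shows to be optimal.

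Our starting point is Qing's proof [Q] that a conformally compact Einstein manifold with round conformal infinity is hyperbolic. He takes a positive eigenfunction $u$ and studies $u^2-|du|^2$, which is the scalar curvature of the metric $u^{-2}g$ up to a constant factor. By a Bochner formula of Lee [L], the Laplacian of this quantity is $-2|Ddu-ug|^2$, so it is controlled by its behavior at the boundary. The following calculation is the counterpart for \eqref{MF}, with $e^{-\phi}$ as the positive function.

\begin{lemma}\label{Bochner}
Suppose that $g_{j\bar k}=\phi_{j\bar k}$ is a K\"ahler metric with $\det g=c\,e^{-(n+1)\phi}$. Put
$$w=|\partial\phi|_g^2,\qquad Q=e^{-\phi}(1+w),\qquad A_{jk}=-e^{\phi}\,\nabla_j\nabla_ke^{-\phi}.$$
Then
\begin{equation}\label{boch}
\Delta Q=e^{-\phi}|A|^2,\qquad|\partial Q|_g^2\le e^{-2\phi}w\,|A|^2 .
\end{equation}
\end{lemma}

Here $\Delta=g^{j\bar k}\partial_j\partial_{\bar k}$. As in [Q], the function $Q$ measures a second metric which is flat in the model case: $cQ$ is the volume density of $i\partial\bar\partial e^{\phi}$.

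Qing remarks that one would like to conclude directly from the Bochner formula, but that his decay estimate just falls short; he uses the positive mass theorem instead. In our setting the direct route succeeds once $Q$ is replaced by $(Q-1)^{1/(n+1)}$. This function is still subharmonic. For exactly this power, a Pohozaev identity reduces its boundary flux to a nonpositive gradient term. Combining a subharmonic function with a Pohozaev identity is an old device, going back to Weinberger [W].

Section 1 contains computations for the model potentials and on the sphere. In Section 2 we recall what we need from pluripotential theory and show that finite energy solutions are smooth up to the boundary. Theorem \ref{A} is proved in Section 3, and Theorems \ref{B} and \ref{C} in Section 4.

\section{On the Fubini--Study potentials and the sphere}

We begin with the model, and fix notation along the way. Let
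$$\rho=|z|^2-1,\qquad Z=\sum z_j\partial_j,$$
and let $\sigma$ be the rotation invariant probability measure on $S$. With our normalizations $(dd^cu)^n=\det(u_{j\bar k})\,\nu$ for smooth $u$, and
\begin{equation}\label{euclid}
\int_B\sum\partial_jF^j\,d\nu=n\int_S\sum F^j\bar z_j\,d\sigma .
\end{equation}

For $0<t<1$ put $\phi_t=\log(1-t+t|z|^2)$. Then
$$\det(\phi_t)_{j\bar k}=t^n(1-t)e^{-(n+1)\phi_t},\qquad w=\frac{t|z|^2}{1-t},\qquad Q=\frac1{1-t}.$$
Let $x=Z\phi_t$, which increases from $0$ to $t$ along each radius. The Monge--Amp\`ere mass of $\phi_t$ in a centered ball is $x^n$, and $e^{\phi_t}=(1-t)/(1-x)$. Therefore $u_t=(n+1)\phi_t$ solves \eqref{MF} with $a=(n+1)^nt^n$, and
\begin{equation}\label{model}
\int_Be^{-u_t}\,d\nu=\frac1{1-t},\qquad e(u_t)=(n+1)^{n+1}\int_0^t\frac{x^n}{1-x}\,dx .
\end{equation}

Next we turn to the sphere. By unitary invariance it is enough to compute at $p=(0,\dots,0,1)$. Greek indices run from $1$ to $n-1$, so the vectors $\partial_\alpha$ are tangent to $S$ at $p$. For a real function $f$ on $S$, extended arbitrarily, set at $p$
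$$|\partial_bf|^2=\sum|f_\alpha|^2,\qquad\Box f=\sum f_{\alpha\bar\alpha}-(n-1)\re Zf .$$
Then $\Box=\frac14(\Delta_S-T^2)$, where $T$ is the unit field generating $z\mapsto e^{i\theta}z$. Hence, for real $f$ and $h$,
\begin{equation}\label{parts}
\int_Sf\,\Box h\,d\sigma=-\int_S\re\sum f_\alpha h_{\bar\alpha}\,d\sigma .
\end{equation}

Now let $\phi\in C^\infty(\bar B)$ be any strictly psh function vanishing on $S$. Write $\phi=\ell\rho$ with $\ell$ smooth. By the Hopf lemma
$$\lambda=\ell|_S=Z\phi|_S>0 .$$
The ordinary second derivatives of $\phi$ at $p$ are
\begin{equation}\label{hess}
\phi_{\alpha\bar\beta}=\lambda\delta_{\alpha\beta},\qquad\phi_{\alpha\bar n}=\phi_{\alpha n}=\lambda_\alpha,\qquad\phi_{n\bar n}=\lambda+2\re\ell_n,\qquad\phi_{nn}=2\ell_n .
\end{equation}
So, with $g_{j\bar k}=\phi_{j\bar k}$,
\begin{equation}\label{det}
\det g=\lambda^{n-1}\big(\phi_{n\bar n}-\lambda^{-1}|\partial_b\lambda|^2\big)\quad\text{at }p.
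\end{equation}
Let $Y^j=g^{j\bar k}\phi_{\bar k}$, so that $w=Y\phi$. Near $S$ put $\xi=Y/w$, so that $\xi\phi=1$.

\begin{lemma}\label{sphere}
Let $\eta=1/\ell$. On $S$ we have
\begin{gather}
w\det g=\lambda^{n+1},\qquad\xi^j=\eta z_j+\eta_{\bar j}-z_j\bar Z\eta,\label{xi}\\
\re\sum\partial_j\xi^j=n\eta+\Box\eta-\frac1w .\label{divxi}
\end{gather}
Moreover, with $d\mu=\det g\,d\nu$ and for real $f,h\in C^\infty(\bar B)$,
\begin{equation}\label{green}
\int_B(f\Delta h-h\Delta f)\,d\mu=n\int_S\lambda^n\re(f\,\xi h-h\,\xi f)\,d\sigma .
\end{equation}
\end{lemma}

\begin{proof}
At $p$ we have $\phi_\alpha=0$ and $\phi_n=\lambda$, so $\xi^n=\eta$. The equations $\sum_j\xi^j\phi_{j\bar k}=\phi_{\bar k}/w$ with $k<n$ give
$$\xi^\alpha=-\lambda_{\bar\alpha}/\lambda^2=\eta_{\bar\alpha}.$$
The equation with $k=n$ gives
\begin{equation}\label{nn}
\phi_{n\bar n}-\lambda^{-1}|\partial_b\lambda|^2=\lambda^2/w .
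\end{equation}
Together with \eqref{det}, this proves \eqref{xi} at $p$, and hence on $S$.

Since $\partial_\alpha$ is tangential at $p$, we may differentiate \eqref{xi} to get
$$\re\sum\partial_\alpha\xi^\alpha=(n-1)\eta+\Box\eta .$$
For the remaining term, apply $\partial_n$ to $\sum\xi^j\phi_j=1$ and use \eqref{hess}:
$$\lambda\,\partial_n\xi^n=-\sum\xi^j\phi_{jn}=\lambda^{-2}|\partial_b\lambda|^2-2\lambda^{-1}\ell_n .$$
By \eqref{hess} and \eqref{nn},
$$2\re\ell_n=\lambda^2/w+\lambda^{-1}|\partial_b\lambda|^2-\lambda .$$
So $\re\partial_n\xi^n=\eta-1/w$, which proves \eqref{divxi}.

Finally, $\det g\,\Delta h=\partial_{\bar k}(\det g\,g^{j\bar k}h_j)$ because $g$ is K\"ahler. On $S$ we have $z_k=\phi_{\bar k}/\lambda$, so
$$\det g\,g^{j\bar k}h_jz_k=\lambda^{-1}w\det g\;\xi h=\lambda^n\xi h .$$
Now \eqref{green} follows from \eqref{euclid}.
\end{proof}

\section{Finite energy solutions and their regularity}

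We first recall the standard facts that we use. Let $\Omega$ be bounded and hyperconvex. The class $\cE_0(\Omega)$ consists of the bounded psh functions that tend to $0$ at $\partial\Omega$ and have finite total Monge--Amp\`ere mass. Decreasing limits of sequences in $\cE_0$ with bounded energy form $\cE^1$. Those with bounded mass form $\mathcal F$. The following properties are due to Cegrell [C1], [C2].

\begin{itemize}
\item The three classes are convex cones. If $u$ belongs to one of them and $v$ is psh with $u\le v\le0$, then $v$ belongs to it too. In $\cE^1$ we then have $e(v)\le e(u)$, and in $\mathcal F$ the mass of $v$ is at most that of $u$.
\item Each element of $\cE^1$ or $\mathcal F$ is a decreasing limit of continuous functions in $\cE_0$. A decreasing sequence in $\cE^1$ with bounded energy has its limit in $\cE^1$, and the energies converge.
\item A function in $\cE^1$ is determined by its Monge--Amp\`ere measure, and integration by parts is valid in $\cE^1$.
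\end{itemize}

Integration by parts gives
$$e(u)-e(v)=\sum_{k=0}^n\int(v-u)\,(dd^cu)^k\wedge(dd^cv)^{n-k},$$
and shows that the terms are nondecreasing in $k$. Thus
\begin{equation}\label{en1}
(n+1)\int(v-u)(dd^cv)^n\le e(u)-e(v).
\end{equation}
When $u\le v$ all terms are nonnegative, and
\begin{equation}\label{en2}
\int(v-u)(dd^cv)^n\le\int(v-u)(dd^cu)^n\le e(u)-e(v).
\end{equation}

We also need two estimates on the ball. The first is the subcritical inequality of Berman and Berndtsson.

\begin{lemma}[{[BB1]}]\label{quasi}
For each $\delta>0$ there is $C_\delta$ such that every $u\in\cE^1(B)$ satisfies
$$\log\int_Be^{-u}\,d\nu\le\frac{1+\delta}{(n+1)^{n+1}}\,e(u)+C_\delta .$$
\end{lemma}

Applied to $2u$, it bounds $\|e^{-u}\|_{L^2}$ in terms of $e(u)$.

\begin{lemma}[{[CP]}]\label{L2}
For $0\le f\in L^2(B)$ there is a unique psh function $v_f\in C(\bar B)$ with $(dd^cv_f)^n=f\nu$ and $v_f=0$ on $S$. It satisfies $\|v_f\|_\infty\le C\|f\|_{L^2}^{1/n}$.
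\end{lemma}

Let $f,h\ge0$ be continuous on $\bar B$, and put $k=|f^{1/n}-h^{1/n}|^n$. The Minkowski inequality for Monge--Amp\`ere measures and the comparison principle [BT1] give $v_h+v_k\le v_f$ and $v_f+v_k\le v_h$. Therefore
\begin{equation}\label{stab}
\|v_f-v_h\|_\infty\le C\,\|f^{1/n}-h^{1/n}\|_{L^{2n}} .
\end{equation}

\begin{lemma}\label{reg}
Suppose that $u\in\cE^1(B)$ solves \eqref{MF}. Then $u\in C^\infty(\bar B)$, and $u$ is strictly psh on $\bar B$.
\end{lemma}

\begin{proof}
Write the equation as $(dd^cu)^n=be^{-u}\nu$, with $b>0$ constant. The density lies in $L^2$. By Lemma \ref{L2} and uniqueness in $\cE^1$, the function $u$ is continuous on $\bar B$ and vanishes on $S$. So the density is bounded, and $u\ge C\rho$ by comparison. Hence the Riesz measure of $u$ has finite mass, and $u\in W^{1,2}(B)$.

\emph{Step 1. Rotations.} For $U\in U(n)$ the function $u\circ U$ solves the same equation. With $d=u\circ U-u$, estimate \eqref{stab} gives
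$$\|d\|_\infty\le C\|d\|_{L^{2n}}\le C\|d\|_\infty^{1-1/n}\|d\|_{L^2}^{1/n}.$$
Therefore
\begin{equation}\label{rot}
\|u\circ U-u\|_\infty\le C\|u\circ U-u\|_{L^2}\le C|U-I| .
\end{equation}

Let $u_i$ be the convolution of $u((1-1/i)z)$ with a radial mollifier of radius $1/(2i)$. The $u_i$ are smooth and psh on $\bar B$, and they converge uniformly to $u$. They inherit \eqref{rot}, so $|Xu_i|\le C$ for the vector fields $X$ in a fixed basis of $\mathfrak u(n)$.

By [CKNS] there is a strictly psh $v=v^{(i)}\in C^\infty(\bar B)$ with
$$\det(v_{j\bar k})=be^{-u_i},\qquad v=0\ \text{ on }S.$$
By \eqref{stab}, $v^{(i)}\to u$ uniformly. We now estimate $v$ independently of $i$.

\emph{Step 2. The boundary.} Comparison gives $C\rho\le v\le C^{-1}\rho$. So $\lambda=Zv|_S$ lies between two positive constants.

Let $L=v^{j\bar k}\partial_j\partial_{\bar k}$. Then $Lv=n$, and $L(Xv)=-Xu_i$ by unitary invariance. Also $Xv=0$ on $S$. The maximum principle gives $|Xv|\le-Cv$. The fields $X$ commute with $Z$, so $|X\lambda|\le C$ on $S$.

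These fields span the tangent spaces of $S$. Hence \eqref{hess} and \eqref{det} show that $\Theta=\sum v_{k\bar k}$ is bounded on $S$.

\emph{Step 3. The interior.} We use the device of [P] and [BBEGZ]. The Aubin--Yau inequality with flat background reads
$$L\log\Theta\ge\Theta^{-1}\sum_k\big(\log\det(v_{j\bar l})\big)_{k\bar k}=-\Theta^{-1}\sum_k(u_i)_{k\bar k}.$$
Since $u_i$ is psh and $(v^{j\bar k})\ge\Theta^{-1}I$, the right side is at least $-Lu_i$. So $\log\Theta+u_i$ attains its maximum on $S$, and $\Theta\le C$ on $\bar B$.

\emph{Step 4. Higher derivatives.} By Step 3 the $v^{(i)}$ are bounded in $W^{2,q}(B)$ for all $q<\infty$. So $u\in C^1(\bar B)$, and the $u_i$ are uniformly Lipschitz.

The eigenvalues of $(v_{j\bar k})$ lie between two positive constants. Thus there is a fixed compact set $\mathcal P$ of positive Hermitian matrices of determinant one such that
$$\min_{P\in\mathcal P}\sum P^{j\bar k}v_{j\bar k}=n\,(be^{-u_i})^{1/n}.$$
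This is a uniformly elliptic Bellman equation with constant coefficients. For such equations, with zero boundary data on a smooth domain, the global $C^{2,\alpha}$ norm is bounded by the $C^\alpha$ norm of the right side, for some $\alpha>0$ [S].

Hence $u\in C^{2,\alpha}(\bar B)$, and $(u_{j\bar k})$ is positive definite on $\bar B$. Schauder theory finishes the proof.
\end{proof}

\section{The Bochner formula and the boundary flux}

We first verify the calculation stated in the introduction.

\begin{proof}[Proof of Lemma \ref{Bochner}]
We use covariant derivatives in a unitary frame, and sum over repeated indices. We have
$$\nabla_{\bar k}\phi_j=\delta_{jk},\qquad R_{j\bar k}=(n+1)\delta_{jk},\qquad A_{jk}=\nabla_j\phi_k-\phi_j\phi_k .$$
From $w=\phi_k\phi_{\bar k}$ we get
$$w_j=(\nabla_j\phi_k)\phi_{\bar k}+\phi_j=A_{jk}\phi_{\bar k}+(1+w)\phi_j .$$
Thus
\begin{equation}\label{dQ}
Q_j=e^{-\phi}A_{jk}\phi_{\bar k},
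\end{equation}
which gives the inequality in \eqref{boch}.

Since $\Delta\phi=n$, the Ricci identity yields
$$\nabla_{\bar j}\nabla_j\phi_k=R_{k\bar l}\phi_l=(n+1)\phi_k .$$
Also $\nabla_{\bar j}(\phi_j\phi_k)=(n+1)\phi_k$. So $\nabla_{\bar j}A_{jk}=0$, and differentiating \eqref{dQ} gives
$$\Delta Q=e^{-\phi}A_{jk}\big(\nabla_{\bar j}\phi_{\bar k}-\phi_{\bar j}\phi_{\bar k}\big)=e^{-\phi}|A|^2 .\qedhere$$
\end{proof}

For the rest of this section $\phi\in C^\infty(\bar B)$ is strictly psh and
\begin{equation}\label{KE}
\det(\phi_{j\bar k})=c\,e^{-(n+1)\phi}\ \text{ in }B,\qquad\phi=0\ \text{ on }S,
\end{equation}
with $c>0$ constant. We use the notation of Section 1. By \eqref{xi},
\begin{equation}\label{wb}
Q-1=w=\lambda^{n+1}/c\quad\text{on }S.
\end{equation}
The derivative of $Q$ in the direction $\xi$ is also determined by $\lambda$ alone.

\begin{lemma}\label{flux}
On $S$ we have
$$c\,\re\xi Q=n\big(c-\lambda^n+\lambda^{n+1}\big)-\lambda^{n+1}\,\Box(\lambda^{-1}).$$
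\end{lemma}

\begin{proof}
The divergence of $Y$ with respect to $g$ is $\Delta\phi=n$. That is,
$$\sum\partial_jY^j+Y\log\det g=n .$$
By \eqref{KE} this says $\sum\partial_jY^j=n+(n+1)w$. Substituting $Y=w\xi$ and using \eqref{divxi}, we find on $S$
$$\re\xi w=(n+1)(1+w)-w(n\eta+\Box\eta).$$
On $S$ we also have $\xi Q=\xi w-(1+w)$. Hence
$$\re\xi Q=n(1+w)-w(n\eta+\Box\eta).$$
Now multiply by $c$ and use \eqref{wb}.
\end{proof}

The first term in Lemma \ref{flux} has mean zero. This is the Pohozaev identity for \eqref{KE} (compare [Li]). We derive it from an eigenfunction of $g$.

\begin{lemma}\label{poh}
We have
$$\int_S\big(c-\lambda^n+\lambda^{n+1}\big)\,d\sigma=0 .$$
\end{lemma}

\begin{proof}
Let $f=\re Z\phi$, so that $f=\lambda$ on $S$. Differentiating \eqref{KE} along $Z$ gives
$$\Delta f=n-(n+1)f .$$
We apply \eqref{green} to the pairs $(1,\phi)$ and $(f,\phi)$, and obtain
$$\mu(B)=\int_S\lambda^n\,d\sigma,\qquad\int_B\big[(n+(n+1)\phi)f-n\phi\big]\,d\mu=n\int_S\lambda^{n+1}\,d\sigma .$$

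Put $F=-c(1+\phi)e^{-(n+1)\phi}$. Then $\re ZF=(n+(n+1)\phi)f\det g$, and $F=-c$ on $S$. By \eqref{euclid} with $F^j=z_jF$,
$$\int_B(n+(n+1)\phi)f\,d\mu=-nc+n\int_B(1+\phi)\,d\mu .$$
Thus $\int_S\lambda^{n+1}\,d\sigma=\mu(B)-c$, as claimed.
\end{proof}

The flux of $Q$ carries the weight $\lambda^n$ from \eqref{green}, whereas Lemma \ref{poh} has no weight. By \eqref{wb}, passing to $(Q-1)^{1/(n+1)}$ removes the weight. This explains the choice made in the next proof.

\begin{theorem}\label{smooth}
Every strictly psh solution $\phi\in C^\infty(\bar B)$ of \eqref{KE} equals $\phi_t$ for some $t\in(0,1)$.
\end{theorem}

\begin{proof}
Since $\phi<0$ in $B$ and $w>0$ on $S$, we have
$$Q-1=e^{-\phi}w+(e^{-\phi}-1)>0\quad\text{on }\bar B .$$
In particular $Q-1\ge e^{-\phi}w$. The function $\Psi=(n+1)(Q-1)^{1/(n+1)}$ is therefore smooth on $\bar B$, and by \eqref{boch}
\begin{align*}
\Delta\Psi&=(Q-1)^{-\frac n{n+1}}\Big(\Delta Q-\frac n{n+1}\,\frac{|\partial Q|^2}{Q-1}\Big)\\
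&\ge\frac1{n+1}\,(Q-1)^{-\frac n{n+1}}e^{-\phi}|A|^2 .
\end{align*}

On $S$, \eqref{wb} gives $\lambda^n\,\xi\Psi=c^{n/(n+1)}\,\xi Q$. So \eqref{green}, Lemmas \ref{flux} and \ref{poh}, and \eqref{parts} yield
\begin{align*}
\int_B\Delta\Psi\,d\mu&=n\,c^{\frac n{n+1}}\int_S\re\xi Q\,d\sigma\\
&=-n\,c^{-\frac1{n+1}}\int_S\lambda^{n+1}\,\Box(\lambda^{-1})\,d\sigma\\
&=-n(n+1)\,c^{-\frac1{n+1}}\int_S\lambda^{n-2}|\partial_b\lambda|^2\,d\sigma\le0 .
\end{align*}
We conclude that $A\equiv0$.

By \eqref{dQ} the function $Q$ is constant, so by \eqref{wb} $\lambda$ is a constant $t>0$. Lemma \ref{poh} gives $c=t^n(1-t)$. Hence $t<1$, $Q=1/(1-t)$, and $w=t/(1-t)$ on $S$.

The vanishing of $A$ also says that the vector field $e^{-\phi}Y$ is holomorphic. On $S$ it equals $w\xi=Z/(1-t)$, by \eqref{xi}. So $e^{-\phi}Y=Z/(1-t)$ throughout $B$. Applying both sides to $\phi$, we get
$$\frac{Z\phi}{1-t}=e^{-\phi}w=\frac1{1-t}-e^{-\phi}.$$
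In other words, $G=e^\phi-(1-t)$ satisfies $ZG=G$. Taking real parts, we see that $G$ is homogeneous of degree two. Since $G=t$ on $S$, we obtain $G=t|z|^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
By Lemma \ref{reg}, the function $\phi=u/(n+1)$ is a smooth strictly psh solution of \eqref{KE} for some $c>0$. So $u=u_t$ with $0<t<1$. Comparing total masses gives $a=(n+1)^nt^n$.
\end{proof}

\section{The sharp inequalities}

For $a>0$ consider the functional
$$\mathcal G_a(u)=\log\int_Be^{-u}\,d\nu-\frac{e(u)}{(n+1)a}$$
on $\cE^1(B)$. The next lemma is essentially in [BB1]; we include the short argument.

\begin{lemma}\label{max}
Every maximizer of $\mathcal G_a$ solves \eqref{MF}. If $a<(n+1)^n$, a maximizer exists.
\end{lemma}

\begin{proof}
Let $u$ be a maximizer, and let $\pi$ be the probability measure proportional to $e^{-u}\nu$. By Lemma \ref{L2} there is $v\in\cE_0$ with $(dd^cv)^n=a\pi$. By \eqref{en1} and Jensen's inequality,
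$$\mathcal G_a(v)-\mathcal G_a(u)\ge\log\int e^{u-v}\,d\pi-\int(u-v)\,d\pi\ge0 .$$
Equality must hold, so $u-v$ is constant. Hence $(dd^cu)^n=a\pi$.

Now let $a<(n+1)^n$. By Lemma \ref{quasi}, $\mathcal G_a\le C-\epsilon e$ for some $\epsilon>0$. A maximizing sequence $u_i$ therefore has bounded energy, and $e^{-u_i}$ is bounded in $L^2$. After passing to a subsequence, $e(u_i)$ converges, and $u_i$ converges in $L^1_{\rm loc}$ and almost everywhere to a psh function $u$. Then $\int e^{-u_i}d\nu\to\int e^{-u}d\nu$.

The functions $(\sup_{k\ge i}u_k)^*$ decrease to $u$, and their energies are at most $\lim e(u_k)$. So $u\in\cE^1$ and $e(u)\le\lim e(u_k)$. Thus $u$ is a maximizer.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Let $a=(n+1)^nt^n$ with $0<t<1$. By Lemma \ref{max} and Theorem \ref{A}, the maximizer of $\mathcal G_a$ is $u_t$. So \eqref{model} gives, for every $u\in\cE^1(B)$,
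$$\mathcal G_a(u)\le\int_0^t\frac{1-(x/t)^n}{1-x}\,dx\le\int_0^1\frac{1-x^n}{1-x}\,dx=H_n .$$
Letting $t\to1$ we obtain \eqref{Onofri} with $\le$ in place of $<$. A function giving equality would maximize $\mathcal G_{(n+1)^n}$. It would then solve \eqref{MF} with $a=(n+1)^n$, contrary to Theorem \ref{A}.

Finally, by \eqref{model},
$$\log\int_Be^{-u_t}\,d\nu-\frac{e(u_t)}{(n+1)^{n+1}}=\sum_{k=1}^n\frac{t^k}k .$$
As $t\to1$ this tends to $H_n$, while $e(u_t)\to\infty$. So both constants are optimal.
\end{proof}

For a compact set $K\subset\Omega$, the capacity is
$$\capa(K,\Omega)=\sup\Big\{\int_K(dd^cv)^n:\ v\text{ psh in }\Omega,\ -1\le v\le0\Big\}.$$
It decreases when $\Omega$ grows. Let $h_K$ be the upper semicontinuous regularization of the supremum of the psh functions $v\le0$ with $v\le-1$ on $K$. We use the following facts from [BT2]. The function $h_K$ lies in $\cE_0(\Omega)$, satisfies $h_K\ge-1$, and equals $-1$ on $K$ outside a pluripolar set. The measure $(dd^ch_K)^n$ is carried by $K$ and has total mass $\capa(K,\Omega)$. In particular $e(h_K)=\capa(K,\Omega)$.

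Given a continuous $u\in\cE_0(\Omega)$ and $s>0$, we write
$$K_s=\{u\le-s\},\qquad h_s=s\,h_{K_s}.$$
Then $u\le h_s$ and $e(h_s)=s^{n+1}\capa(K_s,\Omega)$.

To reach the endpoint in Theorem \ref{C}(ii), we must show that the capacity estimate cannot be nearly sharp at two distant levels. The next lemma does this without symmetrization. Its midpoint argument is of the kind used by Darvas [Da].

\begin{lemma}\label{levels}
Suppose that $u\in\cE_0(\Omega)$ is continuous and $e(u)\le1$. Put $\delta(s)=1-e(h_s)\in[0,1]$. Then for $0<r<s$,
$$1-\frac rs\le2^{n+1}\big(\delta(r)+\delta(s)\big).$$
\end{lemma}

\begin{proof}
Let $v=\frac12(h_r+h_s)$, so that $v\ge u$. On $K_s$ we have
$$v-u\ge\tfrac12(h_r-u)\ge\tfrac12(s-r).$$
Moreover $(dd^cv)^n\ge2^{-n}(dd^ch_s)^n$, and $(dd^ch_s)^n$ is carried by $K_s$ with mass $(1-\delta(s))/s$. Hence
$$\int(v-u)(dd^cv)^n\ge2^{-n-1}\Big(1-\frac rs\Big)\big(1-\delta(s)\big).$$
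On the other hand, \eqref{en2} applied to $v$, $h_r$ and $h_s$ gives
\begin{align*}
\int(v-u)(dd^cv)^n&\le\frac12\int(h_r-u)(dd^cu)^n+\frac12\int(h_s-u)(dd^cu)^n\\
&\le\frac12\big(\delta(r)+\delta(s)\big).
\end{align*}
Therefore $1-r/s\le2^n(\delta(r)+\delta(s))+\delta(s)$, which implies the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
(i) Since $\capa(K,\Omega)\ge\capa(K,B)$, we may assume that $\Omega=B$. Theorem \ref{B} applied to $sh_K$ gives
$$s+\log\nu(K)\le\frac{s^{n+1}\capa(K,B)}{(n+1)^{n+1}}+H_n\qquad\text{for all }s>0 .$$
Choose $s=(n+1)\capa(K,B)^{-1/n}$, or let $s\to\infty$ if the capacity is zero.

(ii) By decreasing approximation and monotone convergence, we may assume that $u$ is continuous and lies in $\cE_0$. Put
$$\tau=s^{(n+1)/n},\qquad D(\tau)=\tau\,\delta(s).$$
Then
$$n\capa(K_s,\Omega)^{-1/n}=n\tau\big(1-\delta(s)\big)^{-1/n}\ge n\tau+D(\tau).$$
So (i) gives
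\begin{equation}\label{layer}
\int_\Omega\big(e^{n(-u)^{(n+1)/n}}-1\big)\,d\nu=\int_0^\infty ne^{n\tau}\nu(K_s)\,d\tau\le n\,e^{H_n}\int_0^\infty e^{-D(\tau)}\,d\tau .
\end{equation}

As in Adams's proof of Moser's lemma [A], it remains to bound the measure of the sets $\{D\le y\}$, for $y>0$. Let $\tau_1<\tau_2$ lie in such a set, and let $s_1<s_2$ be the corresponding levels. Since $(n+1)/n\le2$, Lemma \ref{levels} gives
$$1-\frac{\tau_1}{\tau_2}\le2\Big(1-\frac{s_1}{s_2}\Big)\le\frac{2^{n+3}y}{\tau_1}.$$
If $\tau_1\ge2^{n+4}y$, this forces $\tau_2\le2\tau_1$, and then $\tau_2-\tau_1\le2^{n+4}y$. Thus $|\{D\le y\}|\le2^{n+5}y$, and
$$\int_0^\infty e^{-D}\,d\tau=\int_0^\infty e^{-y}\,|\{D\le y\}|\,dy\le2^{n+5}.$$
With \eqref{layer} and $\nu(\Omega)\le1$, this proves the bound.

To see that the exponent is optimal, fix a ball $B(z_0,R)\subset\Omega$. Let $K$ be the closed concentric ball of radius $r<R$. Then
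$$\kappa=\capa(K,\Omega)\le\capa(K,B(z_0,R))=\big(2\log(R/r)\big)^{-n}.$$
The function $u=\kappa^{-1/(n+1)}h_K$ has energy one, and
$$\int_\Omega\exp\big(\beta(-u)^{\frac{n+1}n}\big)\,d\nu\ge r^{2n}(R/r)^{2\beta}.$$
For $\beta>n$ this is unbounded as $r\to0$.

(iii) Again we may assume that $u\in\cE_0$ is continuous, now with mass at most $m^n$, and that $m>0$. Since $u\le h_s$, the mass of $h_s$ is at most $m^n$. That is, $s^n\capa(K_s,\Omega)\le m^n$. By (i), $\nu(K_s)\le e^{H_n}e^{-ns/m}$. Therefore
$$\int_\Omega e^{-u}\,d\nu\le1+e^{H_n}\int_0^\infty e^{s-ns/m}\,ds=1+\frac{m\,e^{H_n}}{n-m}\le\frac{n\,e^{H_n}}{n-m}.\qedhere$$
\end{proof}

\begin{remark}
By Young's inequality, Theorem \ref{C}(ii) implies \eqref{Onofri} on every bounded hyperconvex domain, with a different additive constant. Theorem \ref{A}, in contrast, uses the geometry of the sphere in Lemmas \ref{flux} and \ref{poh}. We make no claim about uniqueness for \eqref{MF} on other domains.
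\end{remark}

\end{document}
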